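\documentclass[a4paper,11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fN}{\mathfrak N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
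\newcommand{\trho}{\tilde\rho}
\newcommand{\Wd}{W^{\diamond}}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Paracontrolled Solutions and the Calder\'on Problem\\ for Conductivities of Brownian Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every dimension $n\ge3$ the Dirichlet-to-Neumann map is injective on a set of full measure of log-normal conductivities with less than half a derivative. The result covers all Mat\'ern fields of index $H\ge1/2$, cut off near the boundary, including the exponential covariance. The general uniqueness theorems in these dimensions require one full derivative. The proof renormalizes the complex geometrical optics solutions by the paracontrolled scheme that Catellier and Chouk used for the $\Phi^4_3$ equation.
\end{abstract}
\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain. This paper is about the boundary value problem
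\begin{equation}\label{eq:cond}
\left\{\begin{aligned}\Div(\gamma\nabla u)&=0&&\text{in }\Omega,\\ u&=f&&\text{on }\partial\Omega,\end{aligned}\right.
\end{equation}
and its Dirichlet-to-Neumann map, defined by $\langle\Lambda_\gamma f,v|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v$ for $v\in H^1(\Omega)$. Calder\'on~\cite{Cal} asked whether $\Lambda_\gamma$ determines $\gamma$. We consider this question for the log-normal conductivities
\[
\gamma=e^{2X},\qquad X=m+\chi Y .
\]
Here $\chi\in C_c^\infty(\Omega)$ is a fixed real function and $m$ is an unknown element of $\cM=H_0^{n+3}(\Omega;\R)$. The field $Y$ is real, centered and Gaussian, with
\begin{equation}\label{eq:S}
\E[Y(x)Y(y)]=\int_{\R^n}e^{il\cdot(x-y)}S(l)\dd l,\qquad S\text{ radial},\qquad 0\le S(l)\le C\langle l\rangle^{-n-1},
\end{equation}
where $\langle l\rangle=(1+|l|^2)^{1/2}$. Nothing is assumed to be small. The main examples are the Mat\'ern fields, $S(l)=c(a^2+|l|^2)^{-n/2-H}$ with $H\ge1/2$. The endpoint $H=1/2$ is the covariance $e^{-a|x-y|}$, a standard model of heterogeneous media~\cite{Cha}. Along each line this field is an Ornstein--Uhlenbeck process. So $\gamma$ is H\"older continuous of every order below $1/2$, and it is not in $W^{1,1}$ on any open set where $\chi\neq0$.

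To see the difficulty, recall the classical argument. The substitution $u=e^{-X}w$ turns \eqref{eq:cond} into $(-\Delta+q)w=0$, with
\begin{equation}\label{eq:q}
q=\Delta X+|\nabla X|^2 .
\end{equation}
One builds solutions close to harmonic exponentials of large frequency $\tau$. Their boundary values give a number $\mathbf t_\tau$, the scattering transform, which tends to a Fourier coefficient of $q$. For $H=1/2$ two divergences appear. First, $\nabla X$ is a distribution of regularity below $-1/2$, so its square is undefined. Second, the quadratic term of the Born series contains a resonant product whose mean is of order $\tau$. This is exactly the size at which a potential stops being a small perturbation, and the solutions do not approach the harmonic exponentials. Our aim is to renormalize both products and to deduce that $\Lambda_\gamma$ determines $\gamma$ almost surely.

\smallskip
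For $n\ge3$, uniqueness was proved for piecewise analytic conductivities by Kohn and Vogelius~\cite{KV} and for smooth ones by Sylvester and Uhlmann~\cite{SU}. Reconstruction is due to Nachman~\cite{Na} and Novikov~\cite{No}. The regularity was lowered to $3/2$ derivatives in~\cite{Bro,PPU}, to $C^1$ by Haberman and Tataru~\cite{HT}, and to Lipschitz by Caro and Rogers~\cite{CR}. Haberman~\cite{Hab} reached $W^{1,n}$ for $n=3,4$, and~\cite{HKL,PV} treat spaces $W^{s,p}$ with $s\ge1$ in higher dimensions. In the plane, bounded measurable conductivities are allowed~\cite{AP}.

Apart from piecewise regular classes, all the results that we know for $n\ge3$ need at least one derivative, and going below this threshold is a long-standing problem. The threshold is a natural one. For anisotropic H\"older coefficients unique continuation can fail~\cite{Pl}, and so can uniqueness from partial boundary data~\cite{DKN}. Rough random potentials were studied in inverse scattering in~\cite{LPS,CHL}, where the object recovered is the local strength of the covariance. Log-normal priors are used in Bayesian impedance tomography~\cite{DS}, and the consistency theory of~\cite{AN} concerns conductivities with several derivatives. To our knowledge, no uniqueness theorem was available for the Mat\'ern conductivities with $H<1$.

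\smallskip
Our method is the one by which Catellier and Chouk~\cite{CC} solved the $\Phi^4_3$ equation, using the paracontrolled distributions of~\cite{GIP} (see also~\cite{AC} for Schr\"odinger operators). The singular products are reduced to finitely many explicit functions of the noise, and the divergent means of these are subtracted. The solution is then an explicit rough term, modulated by a regular one, plus a better remainder. Here this has to be done uniformly in $\tau$, for an operator whose symbol vanishes on a sphere of radius $\tau$.

The result is obtained from an analytic statement and a probabilistic one. The first says that the renormalized form of \eqref{eq:q} can be inverted. It concerns \emph{rough pairs} $(X,q)$, introduced in Definition~\ref{def:rough}. In such a pair $X$ has H\"older regularity $1/2-$, and
\[
q=\lim_{M\to\infty}\big(\Delta X_M+|\nabla X_M|^2-C_M\big)
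\]
at a prescribed rate, where $X_M$ is a mollification of $X$ and the $C_M$ are given counterterms.

\begin{theorem}\label{th:analytic}
If $(X_1,q)$ and $(X_2,q)$ are rough pairs for the same counterterms, then $X_1-X_2$ is constant.
\end{theorem}

The second says that the renormalized potential exists and can be read from the boundary.

\begin{theorem}\label{th:prob}
Assume \eqref{eq:S}. There are deterministic counterterms and a Borel set $\cY\subset C(\R^n)$, with $\mathbb P(Y\in\cY)=1$, such that the following holds.
\begin{enumerate}
\item For all $(m,Y)\in\cM\times\cY$, the function $X=m+\chi Y$ belongs to a rough pair $(X,q^\diamond(X))$.
\item If $X_1,X_2$ are two such functions and $\Lambda_{e^{2X_1}}=\Lambda_{e^{2X_2}}$, then $q^\diamond(X_1)=q^\diamond(X_2)$.
\end{enumerate}
\end{theorem}

Since $X_1$ and $X_2$ vanish outside $\Omega$, the two theorems give our main result. No renormalization appears in its statement.

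\begin{corollary}[Almost sure uniqueness]\label{cor:main}
Let $n\ge3$ and assume \eqref{eq:S}. The map $\gamma\mapsto\Lambda_\gamma$ is injective on
\[
\mathcal G=\big\{e^{2(m+\chi Y)}:\ m\in\cM,\ Y\in\cY\big\},\qquad\text{where }\ \mathbb P(Y\in\cY)=1 .
\]
\end{corollary}

The cutoff can be traded for knowledge of the field near the boundary.

\begin{corollary}\label{cor:nocut}
There is a set $\cY'$ of full measure with the following property. If $Y_1,Y_2\in\cY'$ agree in a neighbourhood of $\partial\Omega$ in $\R^n$, and $\Lambda_{e^{2Y_1}}=\Lambda_{e^{2Y_2}}$, then $Y_1=Y_2$ in $\Omega$.
\end{corollary}

\begin{remark}
By inner regularity $\cY$, and then $\mathcal G\subset C(\overline\Omega)$, can be taken $\sigma$-compact. Hence $\gamma$ is a Borel function of $\Lambda_\gamma$ on $\mathcal G$. Both conductivities in Corollary~\ref{cor:main} must lie in $\mathcal G$: we do not prove uniqueness among all H\"older conductivities. We also leave out $H<1/2$, where the resonant mean has size $\tau^{2-2H}$ and is no longer absorbed by the Carleman estimate of Appendix~\ref{app}.
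\end{remark}

\paragraph{Plan of the paper.}
Section~\ref{sec:para} proves Theorem~\ref{th:analytic}, derives the renormalized equation and lists the stochastic objects that it requires. Section~\ref{sec:fixed} is deterministic. It solves that equation and shows that the scattering transform depends only on $\Lambda_\gamma$. Section~\ref{sec:ren} estimates the stochastic objects, identifies the limit of the scattering transform and proves Theorem~\ref{th:prob}. A Green operator is constructed in the appendix.

\section{Paracontrolled calculus for the conductivity equation}\label{sec:para}

\subsection{Besov spaces and rough pairs}
We regard $\overline\Omega$ as a subset of a large flat torus $\T$. The letters $M,N$ denote dyadic integers. Let $\Pi_N$ be a smooth radial Fourier cutoff at scale $N$, with symbol $1$ for $|k|\le N$ and $0$ for $|k|\ge2N$. Put $f_M=\Pi_Mf$, $\Delta_1=\Pi_1$ and $\Delta_N=\Pi_N-\Pi_{N/2}$. The space $\cC^\alpha$ has norm $\sup_NN^\alpha\|\Delta_Nf\|_\infty$, and $\cC^{\alpha-}=\bigcap_{\beta<\alpha}\cC^\beta$. Bony's decomposition is
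\[
fg=f\prec g+f\circ g+f\succ g,\qquad f\prec g=g\succ f=\sum_{N\ge8}\Pi_{N/8}f\,\Delta_Ng .
\]
We use two standard facts \cite[Chapter 2]{BCD}. Multiplication is continuous from $\cC^\alpha\times\cC^{-\beta}$ to $\cC^{-\beta}$ if $\alpha>\beta>0$, and
\begin{equation}\label{eq:comm}
\|\Pi_M(fg)-f\,\Pi_Mg\|_\infty\lesssim M^{-1}\|\nabla f\|_\infty\|g\|_\infty .
\end{equation}

\begin{definition}\label{def:rough}
Fix smooth functions $C_M$ on $\T$. A \emph{rough pair} consists of a real function $X\in\cC^{1/2-}$ and a distribution $q$ such that, for every $\eps>0$ and all $M\ge4N$,
\[
\big\|\Pi_N\big(q-\Delta X_M-|\nabla X_M|^2+C_M\big)\big\|_\infty\lesssim_\eps N^{3/2}M^{-1/2+\eps}.
\]
\end{definition}

In Theorem~\ref{th:analytic} nothing is assumed about the mixed product $\nabla X_1\cdot\nabla X_2$. We get around it by showing that the difference is smoother than either function.

\begin{proof}[Proof of Theorem~\ref{th:analytic}]
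Below $\eps>0$ is arbitrarily small and may change from line to line. Let $s=X_1+X_2$, $h=X_1-X_2$ and $r_M=\Delta h_M+\nabla h_M\cdot\nabla s_M$. Subtracting the two hypotheses gives
\begin{equation}\label{eq:rM}
\|\Pi_Nr_M\|_\infty\lesssim N^{3/2}M^{-1/2+\eps},\qquad M\ge4N .
\end{equation}
Suppose that $h\in\cC^{a-}$ with $a\le3/2$. Summing over blocks,
\begin{equation}\label{eq:bony}
\|\nabla h_M\cdot\nabla s_M-\nabla h_M\prec\nabla s_M\|_\infty\lesssim M^{3/2-a+\eps},
\end{equation}
and $\|\Delta_N(\nabla h_M\prec\nabla s_M)\|_\infty\lesssim N^{1/2+(1-a)_++\eps}$. Therefore, for $N\ge2$ and $M\ge4N$,
\[
N^2\|\Delta_Nh\|_\infty\lesssim M^\eps\big(N^{3/2}M^{-1/2}+M^{3/2-a}+N^{1/2}\big).
\]
We start from $a=1/2$. The choice $M=4N$ gives $a=1$. Then $M\simeq N^{3/2}$ gives $a=5/4$, and $M\simeq N^2$ gives $a=3/2$.

Next let $M$ be large and $M'=M^3$. We have
\[
r_M=\Pi_Mr_{M'}+\nabla h_M\cdot\nabla s_M-\Pi_M(\nabla h_{M'}\cdot\nabla s_{M'}).
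\]
The first term is $O(M^\eps)$ in $L^\infty$ by \eqref{eq:rM}. By \eqref{eq:bony} with $a=3/2$, the two products may be replaced by paraproducts at a cost $O(M^\eps)$. What remains is
\[
\sum_{8\le N\le8M}\Big(\Pi_{N/8}\nabla h\cdot\Pi_M\Delta_N\nabla s-\Pi_M\big(\Pi_{N/8}\nabla h\cdot\Delta_N\nabla s\big)\Big),
\]
which is $O(M^\eps)$ by \eqref{eq:comm}. Together with \eqref{eq:rM}, this yields for all $N$
\[
\|\Delta_Nr_M\|_\infty\lesssim M^\eps\min(1,N^{3/2}M^{-1/2})\le N^{1/4}M^{-1/12+\eps}.
\]
So $r_M\to0$ in $\cC^{-1/4}$. As $e^{s_M}$ is bounded in $\cC^{1/3}$, the distribution $\Div(e^{s_M}\nabla h_M)=e^{s_M}r_M$ tends to zero. Thus $\Div(e^s\nabla h)=0$, and testing against $h\in C^1$ gives $\nabla h=0$.
\end{proof}

\subsection{The strategy and the renormalized equation}
We now work on $\R^n$. We write $e_l(x)=e^{il\cdot x}$ and $D=-i\nabla$, and we identify a symbol with its Fourier multiplier. Pairings $\langle\cdot,\cdot\rangle$ and dot products are bilinear, and $T^t$ is the transpose of $T$.

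Fix $\vartheta\in\R^n$, the frequency at which we want to recover $q^\diamond$. Since $n\ge3$, we can choose orthonormal coordinates in which $\vartheta_1=\vartheta_2=0$. Let $m$ range over a fixed ball of $\cM\subset C^2(\R^n)$ centered at $0$. Implicit constants may depend on $\Omega,\chi,S,\vartheta$ and this ball, and $\tau$ is large in terms of them.

If $\int S|\beta|^2<\infty$, then $\beta(D)Y$ is a stationary Gaussian field with spectral density $S|\beta|^2$. We split $Y$ into the independent fields $Y_<=\one_{|D|\le4\tau}Y$ and $Y_>=Y-Y_<$, and we set
\[
X_<=\chi Y_<,\quad X_>=\chi Y_>,\quad\Phi=m+X_<,\quad g=e^{2X_>}-1,\quad q_\tau=\Delta\Phi+|\nabla\Phi|^2 .
\]
As in~\cite{PPU}, only the smooth part of the conductivity is removed by substitution. Let $u=e^{\tau x_1-\Phi}w$, $v=e^{-\tau x_1-\Phi}z$ and $\nabla^\pm=\nabla\pm\tau\mathbf e_1$. Then
\begin{equation}\label{eq:form}
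\begin{split}
\int\gamma\nabla u\cdot\nabla v&=\int\nabla^+w\cdot\nabla^-z+\int q_\tau wz+\int g\,(\nabla^+w-w\nabla\Phi)\cdot(\nabla^-z-z\nabla\Phi)\\
&=:\langle\mathcal Lw,z\rangle .
\end{split}
\end{equation}
Expanding in powers of $Y$ gives $\mathcal L=L+W_1+W_2+W_3$, where $L=-\nabla^+\cdot\nabla^+$,
\begin{align*}
W_1&=(\Delta X_<)-2\nabla^+\cdot X_>\nabla^+,\\
W_2&=|\nabla X_<|^2-2\nabla^+\cdot X_>^2\nabla^++2\nabla^+\cdot X_>(\nabla X_<)-2X_>(\nabla X_<)\cdot\nabla^+,
\end{align*}
and $W_3$ collects the terms which contain $m$ or have degree at least three in $Y$.

Let $\cE$ be the approximate inverse of $L$ given in Proposition~\ref{prop:green} below. The quadratic part of the Born series involves $W_2-W_1\cE W_1$. We shall see that its mean is essentially the potential
\begin{equation}\label{eq:sigma}
\Sigma=\sigma_\tau\chi^2,\qquad\sigma_\tau=\int S(l)|l|^2\,\one_{\{|l|^2<2\tau(l_1^2+l_2^2)^{1/2}\}}\dd l .
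\end{equation}
Note that $0\le\sigma_\tau\lesssim\tau$, and that $\sigma_\tau\simeq\tau$ for the exponential covariance. We therefore move $\Sigma$ into the unperturbed operator and write
\[
\mathcal L=L_0+W,\qquad L_0=L+\Sigma,\qquad W=W_1+W_2+W_3-\Sigma .
\]
The renormalized resonant product is
\[
\Wd=W_2-W_1\cE W_1-\Sigma .
\]
The equation to be solved is
\begin{equation}\label{eq:fp}
w=w_0-GWw,
\end{equation}
where $G$ is a deterministic Green operator for $L_0$ and $L_0w_0=0$ in $\Omega$.

\subsection{Weighted spaces and reference solutions}
Put $\kappa(k)=k-i\tau\mathbf e_1$, so that $\nabla^+=i\kappa(D)$ and $|\kappa|^2=|k|^2+\tau^2$. The symbol of $L$ is
\[
p(k)=\kappa\cdot\kappa=\big(k_1-i\tau+i|k'|\big)\big(k_1-i\tau-i|k'|\big),\qquad k=(k_1,k').
\]
It vanishes on the sphere $\Gamma=\{k_1=0,\ |k|=\tau\}$. If $d(k)$ is the distance to $\Gamma$, then $|p|\simeq d\,(\tau+d)$. We define
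\[
\mu=\tau+|p|,\qquad\nu=\tau^{-1}|\kappa|\,\mu^{-1/2},\qquad P=\one_{\{d\le\tau^{2/3}\}},\qquad Q=1-P .
\]
These symbols are even. From $\tau^2\le|\kappa|^2\le|p|+2\tau^2$ and $|p(k+h)-p(k)|\le2|\kappa||h|+|h|^2$ we get $\mu(k+h)\lesssim\langle h\rangle^2\mu(k)$ and
\begin{equation}\label{eq:nu}
\mu^{-1}\le\nu^2\le2\mu^{-1}+\tau^{-2},\qquad\|\nu\|_\infty\lesssim\tau^{-1/2},\qquad\|Q\nu\|_\infty\lesssim\tau^{-5/6}.
\end{equation}
Following~\cite{HT}, let $\cH_\pm$ be the space $H^{\pm1}(\R^n)$ with the norm $\|f\|_\pm=\|\mu^{\pm1/2}f\|_2$. Multiplication by a fixed test function is bounded on these spaces, uniformly in $\tau$. The norms of $W$ and of its pieces are taken from $\cH_+$ to $\cH_-$, and those of $G$ and of its pieces from $\cH_-$ to $\cH_+$.

We say that $T$ \emph{has coefficient} $f$ if $T=\varpi(D)f\varpi'(D)$ with $\varpi,\varpi'\in\{1,\kappa_1/\tau,\dots,\kappa_n/\tau\}$. Since $|\varpi|\le\nu\mu^{1/2}$, we then have
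\begin{equation}\label{eq:coef}
\|T\|\lesssim\tau^{-1}\|f\|_\infty,\qquad\|QT\|+\|TQ\|\lesssim\tau^{-4/3}\|f\|_\infty,\qquad\|QTQ\|\lesssim\tau^{-5/3}\|f\|_\infty .
\end{equation}
The next proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:green}
There is a deterministic operator $G=\cE+R:\cH_-\to\cH_+$ with the following properties.
\begin{enumerate}
\item $L_0Gf=f$ in $\Omega$ for all $f\in\cH_-$, and $GL_0h=h$ for all $h\in H^1_0(\Omega)$.
\item $\cE$ is a Fourier multiplier, and
\begin{equation}\label{eq:E}
|\cE|\lesssim\mu^{-1},\qquad|1-p\cE|\lesssim|\kappa|\mu^{-1},\qquad|\cE(k+h)-\cE(k)|\lesssim\langle h\rangle^C|\kappa(k)|\mu(k)^{-2}.
\end{equation}
\item $R=\tau\mu^{-1/2}\nu B\nu\mu^{-1/2}$ with $\|B\|_{L^2\to L^2}\lesssim1$.
\end{enumerate}
In particular $\|G\|\lesssim1$ and $\|QR\|+\|RQ\|\lesssim\tau^{-1/3}$.
\end{proposition}

The potential $\Sigma$ changes the amplitude of the exponential solutions, as a magnetic potential does in~\cite{Sun}. Let $\varphi$ be the convolution of $\sigma_\tau\chi^2/(2\tau)$ with $(2\pi(x_1+ix_2))^{-1}$ in the first two variables. Its derivatives are bounded uniformly in $\tau$, and $2\tau(\partial_1+i\partial_2)\varphi=\Sigma$. Fix $\chi_1\in C_c^\infty(\R^n)$ equal to $1$ near $\overline\Omega$, let $k_*=\tau\mathbf e_2\in\Gamma$, and set
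\[
U=\chi_1e^{\varphi}e_{k_*+\vartheta},\qquad V=\chi_1e^{-\varphi}e_{-k_*}.
\]
Then $UV=e_\vartheta$ on $\Omega$. The function $f_0=\chi_1L_0(e^\varphi e_{k_*+\vartheta})=-\chi_1e_{k_*}\Delta(e^\varphi e_\vartheta)$ is bounded in $L^2$, and we put $w_0=U-Gf_0$. We define $z_0$ in the same way from $V$, $L_0^t$ and $G^t$. By Proposition~\ref{prop:green}(1) and its transpose,
\begin{equation}\label{eq:w0}
L_0w_0=L_0^tz_0=0\ \text{ in }\Omega,\qquad\|w_0-U\|_++\|z_0-V\|_+\lesssim\tau^{-1/2}.
\end{equation}

\subsection{The enhanced noise}
The solutions will be controlled by the stationary fields $\Theta^\pm=\theta(\pm D)Y$, where
\[
\theta(l)=\beta_*(l)\,\cE(k_*+l),\qquad\beta_*(l)=\begin{cases}-|l|^2,&|l|\le4\tau,\\2\kappa(k_*)\cdot\kappa(k_*+l),&|l|>4\tau.\end{cases}
\]
From now on $\xi$, $\eta$ and $\zeta$ denote members of the finite lists
\[
\xi\in\{\Delta Y_<,\tau^2Y_>,Y_<,\partial_jY_<\},\quad\eta\in\{Y_<,\partial_jY_<,\tau Y_>\},\quad\zeta\in\{Y_>,\Theta^\pm,\tau^{-1}\partial_j\Theta^\pm\}.
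\]
The operator $W_1$ is a finite sum of operators with coefficients $\psi\xi$, and $W_2$ is a finite sum of operators with coefficients $\psi\eta\eta'$. The $\psi$ are fixed elements of $C_c^\infty(\Omega)$.

\begin{definition}\label{def:N}
The size $\fN=\fN_\tau(Y)$ of the enhanced noise is $1$ plus the sum of
\begin{gather}
\tau^{-3/2}\|\xi\|_{L^\infty(\Omega)},\qquad\tau^{-1/2}\|\eta\|_{L^\infty(\Omega)},\qquad\tau^{1/2}\|\zeta\|_{L^4(\Omega)},\label{N1}\\
\|W_1P\|,\qquad\|PW_1\|,\qquad\tau^{1/6}\|PW_1P\|,\qquad\tau^{1/6}\|P\Wd P\|,\label{N2}\\
\|\Wd U\|_-,\qquad\tau^{1/2}\|\nu\mu^{-1/2}W_1U\|_2,\qquad\|\cE W_1U-\chi U\Theta^+\|_+,\label{N3}
\end{gather}
and of the quantities obtained from \eqref{N3} by replacing $\Wd,W_1,\cE$ by their transposes and $(U,\Theta^+)$ by $(V,\Theta^-)$. We call $Y$ \emph{good} at $\tau$ if $\fN\le\tau^{1/40}$.
\end{definition}

The number $\fN$ does not depend on $m$. Each of its terms is a norm of a polynomial of degree at most two in $Y$.

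\section{The fixed point and the boundary data}\label{sec:fixed}
In this section $Y$ is good, and $a\lessapprox b$ means $a\lesssim\fN^Cb$ for an absolute constant $C$. We have $\|X_>\|_\infty\lesssim\tau^{-1/2}\fN\le1$ and $\|\nabla\Phi\|_\infty\lesssim\tau^{1/2}\fN$. By Taylor's formula for $g$, the operator $W_3$ is a finite sum of operators with coefficients $O(\tau^{1/2}\fN^3)$.

\begin{theorem}\label{th:fp}
The operators $I+GW$ and $I+G^tW^t$ are invertible on $\cH_+$. The solution $w$ of \eqref{eq:fp} and the function $z=(I+G^tW^t)^{-1}z_0$ have the paracontrolled form
\begin{equation}\label{eq:ansatz}
w=U-\chi U\Theta^++w^\sharp,\qquad z=V-\chi V\Theta^-+z^\sharp,\qquad\|w^\sharp\|_++\|z^\sharp\|_+\lessapprox1 .
\end{equation}
\end{theorem}

For comparison, $\|U\|_+\simeq\tau^{1/2}$.

\begin{proof}
By \eqref{eq:coef} and \eqref{N2}, the operators $PW_1P$, $QW_1Q$, $W_3$, $Q(W_2-\Sigma)$ and $(W_2-\Sigma)Q$ have norm $O(\tau^{-1/6}\fN^3)$. So does
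\[
P(W_2-\Sigma)P-PW_1Q\cE W_1P=P\Wd P+(PW_1P)\cE(PW_1P).
\]
Hence $\|W\|\lesssim\fN^2$ and
\[
W=PW_1Q+QW_1P+PW_1Q\cE W_1P+O(\tau^{-1/6}\fN^3),\qquad G=PGP+Q\cE+O(\tau^{-1/3}).
\]
Let $A_1=PGPW_1Q$ and $A_2=Q\cE W_1P$. Multiplying the two expansions gives
\[
I+GW=(I+A_1)(I+A_2)+O(\tau^{-1/6}\fN^3).
\]
The operators $A_i$ need not be small, but $A_i^2=0$ and $\|A_i\|\lesssim\fN$. So the product has the inverse $(I-A_2)(I-A_1)$, of norm $O(\fN^2)$. Since $\tau^{-1/6}\fN^5\le\tau^{-1/24}$, the operator $I+GW$ has an inverse of norm $O(\fN^2)$. Transposing the identity $(I+WG)^{-1}=I-W(I+GW)^{-1}G$ gives an inverse of $I+G^tW^t$, of norm $O(\fN^4)$.

Now put $w_1=-\cE W_1U$. From \eqref{eq:fp} and the definition of $\Wd$,
\[
(I+GW)(w-U-w_1)=(w_0-U)-RW_1U-G\Wd U-GW_3U-G(W-W_1)w_1 .
\]
Each term on the right is $\lessapprox1$ in $\cH_+$. For the first and third terms this is \eqref{eq:w0} and \eqref{N3}. For the other three we use
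\begin{gather*}
\|RW_1U\|_+\lesssim\tau^{1/2}\|\nu\mu^{-1/2}W_1U\|_2,\qquad\|W_3U\|_-\lessapprox\|\nu\|_\infty\tau^{1/2},\\
\|(W-W_1)w_1\|_-\lessapprox\|\nu\|_\infty\,\tau\,\|\nu\mu^{1/2}w_1\|_2\lesssim\tau^{1/2}\|\nu\mu^{-1/2}W_1U\|_2 .
\end{gather*}
The last quantity in \eqref{N3} lets us replace $w_1$ by $-\chi U\Theta^+$. The proof for $z$ is the same, with transposes.
\end{proof}

We define the \emph{scattering transform} by
\[
\mathbf t_\tau(m,Y)=\langle Ww,z_0\rangle ,
\]
and we set it to $0$ when $Y$ is not good. The next argument goes back to~\cite{Na,No}.

\begin{proposition}\label{prop:DN}
Let $Y_1,Y_2$ be good at $\tau$, and let $\gamma_i=e^{2(m_i+\chi Y_i)}$. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\mathbf t_\tau(m_1,Y_1)=\mathbf t_\tau(m_2,Y_2)$.
\end{proposition}
\begin{proof}
We mark the objects attached to $(m_i,Y_i)$ by a superscript $i$. By \eqref{eq:fp} and \eqref{eq:w0}, $\mathcal L^1w^1=0$ in $\Omega$. So $u=e^{\tau x_1-\Phi^1}w^1$ solves $\Div(\gamma_1\nabla u)=0$ there. Let $\tilde u$ solve $\Div(\gamma_2\nabla\tilde u)=0$ in $\Omega$ with the same trace as $u$. Put $\tilde w=e^{-\tau x_1+\Phi^2}\tilde u$ in $\Omega$ and $\tilde w=w^1$ outside. Since the $\Phi^i$ vanish outside $\Omega$, we have $h=\tilde w-w^1\in H^1_0(\Omega)$.

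For a test function $\phi$ on $\R^n$, the two functions $e^{-\tau x_1-\Phi^i}\phi$ have the same trace on $\partial\Omega$. So \eqref{eq:form} and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ give $\mathcal L^2\tilde w=\mathcal L^1w^1$ on $\R^n$, that is
\[
L_0h=W^1w^1-W^2\tilde w .
\]
Apply $G$ and use $GL_0h=h$. We obtain $(I+GW^2)\tilde w=(I+GW^1)w^1=w_0$, and hence $\tilde w=w^2$. The difference of the two scattering transforms is therefore $\langle L_0h,z_0\rangle=\langle h,L_0^tz_0\rangle=0$.
\end{proof}

We shall also need to multiply two paracontrolled solutions. The products will be tested against Gaussian fields whose spectral densities are bounded by multiples of
\[
\rho(l)=\langle l\rangle^{3-n}\langle l/\tau\rangle^{-4}\qquad\text{or}\qquad\trho(l)=\langle l\rangle^{1-n}\langle l/\tau\rangle^{-2}.
\]
We have $\trho\le\rho\le1$, $\|\rho\|_1\lesssim\tau^3$ and $\|\trho\|_1\lesssim\tau$. For $\varrho\in\{\rho,\trho\}$, a function $F$ and a symbol $a$, set
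\[
\|F\|_\varrho^2=\int\varrho|\hat F|^2,\qquad[a]_\varrho^2=\sup_k\int\varrho(l)|a(k+l)|^2\dd l .
\]

\begin{lemma}\label{lem:geom}
For all $r>0$ we have $[\one_{\{d\le r\}}]^2_\rho\lesssim\tau r^2$. Moreover
\[
[\nu]_\rho\lesssim\tau^{1/2},\qquad[P\nu]_\rho\lesssim\tau^{1/3},\qquad[\nu^2]^2_\rho\lesssim\tau^{-1}\log\tau,\qquad[\nu]_{\trho}\lesssim\tau^{-1/2}\log\tau .
\]
\end{lemma}
\begin{proof}
For $r\ge\tau$ the first bound follows from $\|\rho\|_1\lesssim\tau^3$. For $r\le\tau$, slice $\{d\le r\}$ into the spheres $\{k_1=t,\ |k'|=s\}$ with $|t|\le r$ and $|s-\tau|\le r$. These spheres have dimension $n-2$, so the integral of any translate of $|l|^{3-n}$ over one of them is $O(s)=O(\tau)$. This proves the first bound.

By \eqref{eq:nu}, $\nu^2\lesssim\tau^{-1}(1+d)^{-1}\one_{\{d\le\tau\}}+\tau^{-2}$. The three bounds with $\rho$ follow by summing over the dyadic values of $1+d$. For the last one use $d\ge|k_1|$, $\sup_{l_1}\int\trho(l_1,l')\dd l'\lesssim\log\tau$ and $\|\trho\|_1\lesssim\tau$.
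\end{proof}

\begin{notation}
Let $w'=w-U$ and $z'=z-V$. On $w$ or one of its pieces, the superscript $\circ$ stands for any of the operators $1,\tau^{-1}\nabla^+_j$. On $z$ or one of its pieces, it stands for any of $1,\tau^{-1}\nabla_j^-$. Thus $\tau^{-1}\partial_j(wz)$ is a sum of two products $w^\circ z^\circ$.
\end{notation}

\begin{lemma}\label{lem:prod}
If $\|h\|_\infty\le1$, then
\[
\|U^\circ z'^\circ\|_2+\|w'^\circ V^\circ\|_2\lessapprox\tau^{-1/2},\qquad\|w'^\circ z'^\circ\|_1\lessapprox\tau^{-1},\qquad\|h\,w'^\circ z'^\circ\|_\rho\lessapprox\tau^{-1/6}.
\]
\end{lemma}
\begin{proof}
The functions $U^\circ,V^\circ$ are bounded. By \eqref{N1}, the functions $(\chi U\Theta^+)^\circ$ and $(\chi V\Theta^-)^\circ$ are $\lessapprox\tau^{-1/2}$ in $L^2\cap L^4$. By \eqref{eq:nu} and \eqref{eq:ansatz}, $w^{\sharp\circ}$ and $z^{\sharp\circ}$ are $\lessapprox\tau^{-1/2}$ in $L^2$. This proves the first two bounds.

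The Hausdorff--Young inequality gives $\|F\|_\rho\lesssim\|\rho\|_2^{1/2}\|F\|_{4/3}\lesssim\tau^{3/4}\|F\|_{4/3}$. So the products which contain $\Theta^+$ or $\Theta^-$ contribute $\lessapprox\tau^{-1/4}$ to the third bound. For the remaining product we use
\[
\|F\cdot a(D)f\|_\rho\lesssim\|F\|_2\,[a]_\rho\,\|f\|_2,
\]
which is the Cauchy--Schwarz inequality in the convolution integral. It gives
\[
\|h\,w^{\sharp\circ}z^{\sharp\circ}\|_\rho\lesssim\|z^{\sharp\circ}\|_2[P\nu]_\rho\|w^\sharp\|_++\|Qw^{\sharp\circ}\|_2[\nu]_\rho\|z^\sharp\|_+\lessapprox\tau^{-1/6}+\tau^{-1/3}.\qedhere
\]
\end{proof}

\section{Renormalization and construction of the enhanced noise}\label{sec:ren}

\begin{notation}
We write $Z=\cO(a_\tau)$ if $\|Z\|_{L^r(\mathbb P)}\lesssim_{r,\eps}\tau^\eps a_\tau$ for all $r<\infty$ and $\eps>0$. Such bounds can be multiplied, by H\"older's inequality. A field $\beta(D)Y$ is \emph{of type} $\varrho$ if $S|\beta|^2\lesssim\varrho$. By \eqref{eq:S}, the fields $\xi$ are of type $\rho$ and the fields $\eta$ are of type $\trho$.
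\end{notation}

\begin{theorem}\label{th:N}
We have $\fN=\cO(1)$. In particular $Y$ is good with probability $1-O(\tau^{-A})$ for every $A$.
\end{theorem}

The proof takes the next three subsections. We use freely that all moments of a Hilbert-valued Gaussian polynomial of bounded degree are comparable.

\subsection{Random operators}
Let $\mathfrak S_r$ be the Schatten class, and let $(\mathsf g_j)$ be independent standard Gaussian variables. For $2\le r<\infty$, the noncommutative Khintchine inequality~\cite{LP} states that
\begin{equation}\label{eq:nck}
\Big\|\sum_j\mathsf g_jA_j\Big\|_{L^r(\mathbb P;\mathfrak S_r)}\lesssim_r\Big\|\Big(\sum_jA_jA_j^*\Big)^{1/2}\Big\|_{\mathfrak S_r}+\Big\|\Big(\sum_jA_j^*A_j\Big)^{1/2}\Big\|_{\mathfrak S_r}.
\end{equation}
The two terms on the right are the Schatten norms of the row and of the column with entries $A_j$. The next lemma is a form of the random tensor estimate of~\cite{DNY}. The derivation of such estimates from \eqref{eq:nck} appears in~\cite{Bri}.

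\begin{lemma}\label{lem:rand}
Let $\phi,\phi'$ be fields of type $\varrho\in\{\rho,\trho\}$, and write $[\,\cdot\,]=[\,\cdot\,]_\varrho$. Let $\psi,\psi'$ lie in a bounded subset of $C_c^\infty(\R^n)$, and let $a,b,c$ be symbols bounded uniformly in $\tau$. Set
\[
T=a(D)\psi\phi\,c(D),\qquad T'=(1-\E)\big[a(D)\psi\phi\,b(D)\psi'\phi'c(D)\big].
\]
\begin{enumerate}
\item For deterministic $f$ with $\|f\|_2\lesssim1$, we have $\|Tf\|_2=\cO([a])$ and $\|T'f\|_2=\cO([a][b])$.
\item If $a$ or $c$ is supported in $\{|k|\le2\tau\}$, then
\begin{align*}
\|T\|_{L^2\to L^2}&=\cO\big(\tau^{-1}+[a]\|c\|_\infty+\|a\|_\infty[c]\big),\\
\|T'\|_{L^2\to L^2}&=\cO\big(\tau^{-1}+[a][b]\|c\|_\infty+[a]\|b\|_\infty[c]+\|a\|_\infty[b][c]\big).
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
Write $Y=\sum_j\mathsf g_j\int e_lS(l)^{1/2}h_j(l)\dd l$, where $(h_j)$ is an orthonormal basis of $L^2(\R^n)$ with $h_j(-l)=\overline{h_j(l)}$. Then $T'=\sum_{i,j}(\mathsf g_i\mathsf g_j-\delta_{ij})A_{ij}$. Let $\mathsf g'$ be an independent copy of $\mathsf g$. Jensen's inequality and the change of variables $(\mathsf g\pm\mathsf g')/\sqrt2$ bound the $L^r$ norm of $T'$ by twice that of $\sum\mathsf g_i\mathsf g'_jA_{ij}$. Two applications of \eqref{eq:nck} reduce this to the $\mathfrak S_r$ norms of four block operators. They are obtained by using each of $i,j$ as a row index or as a column index.

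We estimate their operator norms. By writing $\psi,\psi'$ as integrals of plane waves we may drop them, because a plane wave only translates the symbols. We identify each index with a frequency variable through the basis $(h_j)$. We must then bound
\[
\iiint\varrho(l)^{1/2}\varrho(l')^{1/2}\,\big|a(k+l+l')\,b(k+l')\,c(k)\big|\,|f_1|\,|f_2|\dd k\dd l\dd l' .
\]
Here $f_1,f_2$ have unit $L^2$ norm, $f_1$ depends on $k$ and on a subset of $\{l,l'\}$, and $f_2$ depends on $k+l+l'$ and on the complementary subset. We apply the Cauchy--Schwarz inequality. If $f_1=f_1(k)$ we get $[a][b]\|c\|_\infty$. If $f_1=f_1(k,l,l')$ we get $\|a\|_\infty[b][c]$. If $f_1=f_1(k,l)$, we group $\varrho(l')^{1/2}a$ with $f_1$ and $\varrho(l)^{1/2}c$ with $f_2$, and we get $[a]\|b\|_\infty[c]$. The last case is the same with $l$ and $l'$ exchanged in the grouping.

Under the support condition in (2), the Hilbert--Schmidt norms of the block operators are $O(\tau^C)$, since $\|\psi\,c(D)\|_{\mathfrak S_2}\lesssim\|\psi\|_2\|c\|_2$ and likewise for $a$. The inequality $\|A\|_{\mathfrak S_r}\le\|A\|^{1-2/r}\|A\|_{\mathfrak S_2}^{2/r}$, with $r$ large, proves (2) for $T'$. For (1), note that $\E\|T'f\|_2^2\le2\sum\|A_{ij}f\|_2^2$, which is controlled by the first of the four cases. The proof for $T$ is the same with one index.
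\end{proof}

\subsection{Renormalization for \texorpdfstring{$W_2-W_1\cE W_1$}{W2 - W1 E W1}}

\begin{proposition}\label{prop:mean}
We have $\|\E\Wd\|\lesssim\tau^{-1}\log\tau$.
\end{proposition}
\begin{proof}
\emph{Reduction to a symbol.} Terms which contain both $Y_<$ and $Y_>$ have mean zero. For stationary fields $\phi,\phi'$, the operator $\E[\phi\,b(D)\phi']$ is a multiplier. Its symbol is the integral of $b(k+l)$ against the cross spectral density.

Consider the terms of $\E[(\Delta X_<)\cE(\Delta X_<)]$ in which a derivative falls on $\chi$. They contain a field of type $\trho$, so their multipliers are bounded by $C[\nu]_\rho[\nu]_{\trho}\lesssim\log\tau$. The analogous terms of $\E|\nabla X_<|^2$ are bounded functions. All these terms have norm $O(\tau^{-1}\log\tau)$ from $\cH_+$ to $\cH_-$.

The terms which are quadratic in $Y_>$ have the form $\kappa_i(D)\chi K(D)\chi\kappa_j(D)$ with $|K|\lesssim\tau^{-1}$. Indeed $\int_{|l|>4\tau}S\lesssim\tau^{-1}$ and $\tau^{-2}[\nu]_\rho^2\lesssim\tau^{-1}$. Commuting $\kappa_i(D)$ and $\kappa_j(D)$ with $\chi$ therefore costs $O(\tau^{-1})$. We conclude that
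\[
\E\Wd=\chi\,(\mathfrak s(D)-\sigma_\tau)\chi+O(\tau^{-1}\log\tau),
\]
where
\begin{align*}
\mathfrak s(k)={}&\int_{|l|\le4\tau}S(l)\Big(|l|^2-|l|^4\cE(k+l)\Big)\dd l\\
&+\int_{|l|>4\tau}S(l)\Big(2p(k)-4\big(p(k)+\kappa(k)\cdot l\big)^2\cE(k+l)\Big)\dd l .
\end{align*}
It suffices to prove that $|\mathfrak s-\sigma_\tau|\lesssim\tau^{-1}\mu\log\tau$. For $d(k)\ge\tau$ this follows from $|\mathfrak s|\lesssim\tau+|\kappa|^2/\tau$. So let $d(k)\le\tau$, let $k_0\in\Gamma$ be a nearest point to $k$, and put $r=1+d(k)\lesssim\mu(k)/\tau$.

\emph{The value on $\Gamma$.} Let $\mathfrak s_0$ be given by the formula for $\mathfrak s(k_0)$ with $1/p$ in place of $\cE$. The integrals converge absolutely by Lemma~\ref{lem:geom}. We have
\[
p(k_0+l)=|l|^2+2\kappa(k_0)\cdot l,\qquad\kappa(k_0)\cdot l=\tau te^{i\alpha},
\]
where $(t,\alpha)$ are polar coordinates for the projection of $l$ on the plane spanned by $k_0$ and $\mathbf e_1$. Since $S$ is radial, we may average over $\alpha$. The average of $(|l|^2+2\tau te^{i\alpha})^{-1}$ is $|l|^{-2}$ if $2\tau t<|l|^2$, and it is $0$ if $2\tau t>|l|^2$. For $|l|>4\tau$ the average of $e^{2i\alpha}(|l|^2+2\tau te^{i\alpha})^{-1}$ is $0$. Hence $\mathfrak s_0=\sigma_\tau$, by \eqref{eq:sigma}.

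\emph{Comparison of $\mathfrak s(k)$ with $\mathfrak s_0$.} In the first integral, the set where $d(k_0+l)\le2r$ contributes $O(r)$ to the difference. This follows from the first bound of Lemma~\ref{lem:geom}, since $|\cE|+|p|^{-1}\lesssim(\tau d)^{-1}$. Outside this set, and also for all $|l|>4\tau$, we have $|p(k_0+l)|\simeq\mu(k+l)$. There \eqref{eq:E} gives
\[
\big|\cE(k+l)-p(k_0+l)^{-1}\big|\lesssim r\,|\kappa(k+l)|\,\mu(k+l)^{-2}.
\]
So the rest of the first integral contributes $O(r\tau[\nu^2]_\rho^2)=O(r\log\tau)$. In the second integral we have $\mu(k+l)\simeq|l|^2$, $|p(k)|\lesssim r\tau$ and
\[
\big|(p(k)+\kappa(k)\cdot l)^2-(\kappa(k_0)\cdot l)^2\big|\lesssim r\tau|l|^2 .
\]
The two integrands thus differ by $O(r\tau S(l))$, which integrates to $O(r)$.
\end{proof}

\subsection{Bounds for the enhanced noise}
\begin{proof}[Proof of Theorem~\ref{th:N}]
\emph{The fields in \eqref{N1}.} Let $\phi$ be a stationary Gaussian field with spectrum in $\{|l|\le N\}$ and variance $v^2$. The Sobolev embedding at scale $1/N$ gives $\big\|\|\phi\|_{L^\infty(\Omega)}\big\|_{L^r(\mathbb P)}\lesssim_rN^{n/r}v$ for $r>n$. We apply this to $Y_<$ and its derivatives, and to the dyadic pieces of $Y_>$, for which $v^2\lesssim N^{-1}$. This bounds $\xi$ and $\eta$.

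Next, $\langle l/\tau\rangle\lesssim\tau^{-1}|\kappa(k_*+l)|$, and
\begin{equation}\label{eq:beta}
S(l)|\beta_*(l)|^2\lesssim\rho(l)\,(\nu^2\mu)(k_*+l),\qquad S(l)\langle l\rangle^2\lesssim\trho(l)\,(\nu^2\mu)(k_*+l).
\end{equation}
So $\Theta^\pm$ and $\tau^{-1}\partial_j\Theta^\pm$ have spectral densities $\lesssim\rho(l)\nu(k_*\pm l)^4$. By Lemma~\ref{lem:geom}, and directly for $Y_>$,
\begin{equation}\label{eq:zeta}
\text{each }\zeta\text{ has spectral density}\lesssim\tau^{-2}\text{ and variance}\lesssim\tau^{-1}\log\tau .
\end{equation}
This gives the $L^4$ bounds.

\emph{The operators in \eqref{N2}.} We use Lemma~\ref{lem:rand}(2) and Lemma~\ref{lem:geom}. The outer symbols $a,c$ are bounded by $\nu$ or $P\nu$. The middle symbol satisfies $|b|\lesssim\nu^2$ for $W_1\cE W_1$, and $b=1$ for $W_2$, where $[1]_{\trho}\lesssim\tau^{1/2}$. We find
\begin{gather*}
\|W_1P\|+\|PW_1\|=\cO(1),\qquad\|PW_1P\|=\cO(\tau^{-1/6}),\\
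\|(1-\E)PW_1\cE W_1P\|=\cO(\tau^{-1/3}),\qquad\|(1-\E)PW_2P\|=\cO(\tau^{-1/2}).
\end{gather*}
Proposition~\ref{prop:mean} takes care of the mean.

\emph{The functions in \eqref{N3}.} Lemma~\ref{lem:rand}(1), with $f=U^\circ$, gives
\[
\|(1-\E)\Wd U\|_-=\cO\big([\nu]_\rho[\nu^2]_\rho+[\nu]_{\trho}[1]_{\trho}\big)=\cO(1)
\]
and $\|\nu\mu^{-1/2}W_1U\|_2=\cO([\nu^2]_\rho)=\cO(\tau^{-1/2})$. Also $\|\E\Wd U\|_-\lesssim\tau^{-1/2}\log\tau$.

The last quantity is a commutator. Let $W_1[l]$ be $W_1$ with $Y$ replaced by $e_l$. Then
\[
\E\|\cE W_1U-\chi U\Theta^+\|_+^2=\int S(l)\,\big\|\cE W_1[l]U-\theta(l)\chi Ue_l\big\|_+^2\dd l .
\]
We have $W_1[l]U=\beta_*(l)\chi Ue_l+\langle l\rangle e_{k_*+l}f_l$, where $f_l$ and $\chi Ue_{-k_*}$ lie in a bounded subset of $C_c^\infty$. By \eqref{eq:E}, the norm under the integral is at most
\[
C\big(|\beta_*(l)|\,|\kappa|\,\mu^{-3/2}+\langle l\rangle\mu^{-1/2}\big),
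\]
with $\kappa$ and $\mu$ evaluated at $k_*+l$. By \eqref{eq:beta}, the integral is $\lesssim\tau[\nu^2]^2_\rho+[\nu]^2_{\trho}\lesssim\log\tau$.

Transposition replaces each symbol $a(k)$ by $a(-k)$, and $V$ oscillates at the frequency $-k_*$. So the same computations apply to the transposed quantities, with $\theta(-l)$ in place of $\theta(l)$.
\end{proof}

\subsection{Renormalization for \texorpdfstring{$|\nabla X|^2$}{|grad X|2}}
On the torus $\T$ we take the counterterms $C_M=\E|\nabla(\chi Y)_M|^2$.

\begin{proposition}\label{prop:q}
Almost surely, for every $m\in\cM$, the function $X=m+\chi Y$ belongs to a rough pair $(X,q^\diamond(X))$. If $\vartheta$ is in the dual lattice of $\T$, then
\[
\int\big(q_\tau-\E|\nabla X_<|^2\big)e_\vartheta\longrightarrow\langle q^\diamond(X),e_\vartheta\rangle\qquad(\tau\to\infty)
\]
in probability, uniformly for $m$ in bounded sets.
\end{proposition}
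\begin{proof}
Let first $m=0$. Kolmogorov's criterion gives $X\in\cC^{1/2-}$. By \eqref{eq:S},
\[
\E|\langle X,\phi\rangle|^2\lesssim\|\chi\phi\|^2_{H^{-(n+1)/2}(\R^n)}\lesssim\|\phi\|^2_{H^{-(n+1)/2}(\T)} .
\]
The variance of a quadratic form in a centered Gaussian vector increases with the covariance operator. We may therefore estimate such variances as if $X$ had uncorrelated Fourier coefficients of variance $\langle k\rangle^{-n-1}$.

Let $Z_M=|\nabla X_M|^2-C_M$ and $M\ge4N$. The quantity $\Pi_N(Z_{2M}-Z_M)(x)$ involves only pairs of frequencies with $M/2\le|k|,|\tilde k|\le4M$ and $|k+\tilde k|\le2N$. Its variance is thus
\[
\lesssim M^nN^nM^{2-2n}\le N^3M^{-1}.
\]
By Bernstein's inequality, the equivalence of moments and the Borel--Cantelli lemma, almost surely
\[
\|\Pi_N(Z_{2M}-Z_M)\|_\infty\lesssim_\eps N^{3/2}M^{-1/2+\eps}
\]
for all such $M,N$. Summing over $M$ gives the rough pair. For $m\ne0$, the additional terms in this increment also involve only frequencies of order $M$. They are $O(M^{-1}M^{1/2+\eps})$ because $m\in C^2$. Consequently
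\[
q^\diamond(m+\chi Y)=q^\diamond(\chi Y)+\Delta m+|\nabla m|^2+2\nabla m\cdot\nabla(\chi Y).
\]

The limit of $\langle Z_M,e_\vartheta\rangle$ in $L^2(\mathbb P)$ is the double Wiener integral with kernel
\[
S(l)^{1/2}S(l')^{1/2}\int e_\vartheta\,\nabla(\chi e_l)\cdot\nabla(\chi e_{l'}),
\]
since this is the pointwise limit of the kernels. The kernel of $(1-\E)\int|\nabla X_<|^2e_\vartheta$ is its restriction to $|l|,|l'|\le4\tau$, so this variable has the same limit. The terms linear in $X_<$ converge, after integration by parts, because $\|X_>\|_\infty=\cO(\tau^{-1/2})$.
\end{proof}

\subsection{Renormalization for the scattering transform}
Theorem~\ref{th:fp} is not precise enough to compute $\mathbf t_\tau$ up to $o(1)$. However, we need $\mathbf t_\tau$ only up to a deterministic constant, so it is enough to know its derivative with respect to the noise. This is in the spirit of the spectral gap method of~\cite{LOTT}.

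Along a smooth path of good data we have
\[
\frac{\mathrm d}{\mathrm ds}\,W(I+GW)^{-1}=(I+WG)^{-1}\dot W(I+GW)^{-1},
\]
and hence $\dot{\mathbf t}_\tau=\langle\dot Ww,z\rangle$. Let $\mathbf r_\tau=\mathbf t_\tau-\int q_\tau e_\vartheta$. Differentiating \eqref{eq:form} gives
\begin{equation}\label{eq:der}
\dot{\mathbf r}_\tau=\int\Delta\dot\Phi\,F_1+\int\nabla\dot\Phi\cdot F_2+2\int\tau^2\dot X_>F_3+2\int\dot X_>\nabla^+U\cdot\nabla^-V,
\end{equation}
where
\begin{align*}
F_1&=wz-UV,\\
F_2&=2g\,wz\,\nabla\Phi+2(wz-UV)\nabla\Phi-g\nabla(wz),\\
F_3&=\tau^{-2}\big[(1+g)(\nabla^+w-w\nabla\Phi)\cdot(\nabla^-z-z\nabla\Phi)-\nabla^+U\cdot\nabla^-V\big].
\end{align*}
We set $F_i=0$ when $Y$ is not good.

\begin{lemma}\label{lem:F}
For each fixed $\psi\in C_c^\infty(\R^n)$,
\[
\sup_m\big(\|\psi F_1\|_\rho+\|\psi F_2\|_{\trho}+\|\psi F_3\|_\rho\big)=\cO(\tau^{-1/6}).
\]
\end{lemma}
\begin{proof}
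All the bounds below are by random variables which do not depend on $m$. Since $\|g\|_\infty+\tau^{-1}\|\nabla\Phi\|_\infty\lessapprox\tau^{-1/2}$, the claims for $F_1$ and $F_3$ follow from Lemma~\ref{lem:prod} and Theorem~\ref{th:N}.

For $F_2$, observe that $\int_{|l|\le\tau^{2/3}}\trho\lesssim\tau^{2/3}$, and that $\trho\lesssim\tau^{-4/3}\rho$ for $|l|\ge\tau^{2/3}$. So $\|F\|_{\trho}=\cO(\tau^{-1/6})$ as soon as
\begin{equation}\label{eq:crit}
\|F\|_\rho=\cO(\tau^{1/3})\qquad\text{and}\qquad\hat F(l)=\cO(\tau^{-1/2})\ \text{ uniformly in }l .
\end{equation}
We insert $wz=UV+(Uz'+w'V)+w'z'$ in $\psi F_2$.

\emph{Terms with $w'z'$.} They have the form $h\,w'^\circ z'^\circ$ with $\|h\|_\infty\lessapprox\tau^{1/2}$. They satisfy \eqref{eq:crit} by Lemma~\ref{lem:prod}.

\emph{Simplification of the other terms.} We drop $g\nabla(UV)$ and $2g(Uz'+w'V)\nabla\Phi$. We also replace $g$ by $2X_>$ and $\Phi$ by $X_<$. Since $\|g-2X_>\|_\infty\lessapprox\tau^{-1}$, Lemma~\ref{lem:prod} shows that the error is $\cO(\tau^{-1/2})$ in $L^2$. What is left is $\psi$ times
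\[
4UVX_>\nabla X_<+2(Uz'+w'V)\nabla X_<-2X_>\nabla(Uz'+w'V).
\]
By \eqref{eq:ansatz},
\[
Uz'+w'V=Uz^\sharp+w^\sharp V-\chi UV\,\Theta,\qquad\Theta=\Theta^++\Theta^- .
\]

\emph{Terms with $z^\sharp$ or $w^\sharp$.} Those with $z^\sharp$ have the form $F=\psi'e_{k_*}\eta\,z^{\sharp\circ}$, with $\psi'$ deterministic and in a bounded subset of $C_c^\infty$. We have $\|F\|_2=\cO(1)$, and Lemma~\ref{lem:rand}(1) gives
\[
|\hat F(l)|\lesssim\|\nu(D)(\psi'\eta\,e_{k_*-l})\|_2\,\|z^\sharp\|_+=\cO([\nu]_{\trho})=\cO(\tau^{-1/2}).
\]
So \eqref{eq:crit} holds. The terms with $w^\sharp$ are treated in the same way.

\emph{Explicit terms.} Those in which the derivative falls on $\chi$ or on $UV$ are $\cO(\tau^{-1/2})$ in $L^2$, by \eqref{eq:zeta} and because $Y_<$ has bounded variance. There remains
\[
F=\psi\chi^2UV\,J,\qquad J=4Y_>\nabla Y_<-2\Theta\nabla Y_<+2Y_>\nabla\Theta .
\]
The field $J$ is stationary and \emph{centered}. For the first product this follows from independence. For the other two it follows from parity, since the symbol $\theta(l)+\theta(-l)$ of $\Theta$ is even and that of $\nabla$ is odd. Moreover $J$ is a sum of products $\eta\zeta$. By Wick's theorem and \eqref{eq:zeta}, its variance is $\lesssim\log\tau$ and its spectral density is $\lesssim\|\trho\|_1\tau^{-2}\lesssim\tau^{-1}$. Hence $\|F\|_2=\cO(1)$ and $\hat F(l)=\cO(\tau^{-1/2})$, and \eqref{eq:crit} holds.
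\end{proof}

\begin{proposition}\label{prop:t}
Let $\vartheta$ be in the dual lattice of $\T$. There are deterministic constants $c_\tau$ such that
\[
\mathbf t_\tau(m,Y)-c_\tau\longrightarrow\langle q^\diamond(m+\chi Y),e_\vartheta\rangle\qquad(\tau\to\infty)
\]
in probability, uniformly for $m$ in bounded subsets of $\cM$.
\end{proposition}
\begin{proof}
Let first $m=0$. We use the Maurey--Pisier rotation~\cite{Pi}. Let $Y'$ be an independent copy of $Y$, and put $Y_s=Y\cos s+Y'\sin s$. For each $s$, the fields $Y_s$ and $\dot Y_s$ are independent copies of $Y$.

Each term of $\fN(Y_s)$ is a norm of a trigonometric polynomial in $s$ of degree at most two. Its supremum is at most five times its mean over a period. So $\sup_s\fN(Y_s)=\cO(1)$, and the event $\mathcal A$ that all the $Y_s$ are good has probability tending to one.

Condition on $Y_s$, and suppose that it is good. The right side of \eqref{eq:der}, with $\dot\Phi=\chi(\dot Y_s)_<$ and $\dot X_>=\chi(\dot Y_s)_>$, is then a centered Gaussian variable. Its standard deviation is
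\[
\lesssim\sum_{\psi\in\{\chi,\partial_j\chi,\Delta\chi\}}\big(\|\psi F_1\|_\rho+\|\psi F_2\|_{\trho}+\|\psi F_3\|_\rho\big)+\tau^{-1}.
\]
For the last term of \eqref{eq:der} we used that all derivatives of $\chi\nabla^+U\cdot\nabla^-V$ are $O(\tau^2)$, while $Y_>$ has no frequency below $4\tau$. Integrating over $s\in[0,\pi/2]$ and applying Lemma~\ref{lem:F}, we get
\[
\E\big[\one_{\mathcal A}\,|\mathbf r_\tau(0,Y)-\mathbf r_\tau(0,Y')|\big]\lesssim_\eps\tau^{-1/6+\eps}.
\]
By Markov's inequality and Fubini's theorem we can freeze $Y'$. This gives constants $c'_\tau$ with
\[
\mathbb P\big(|\mathbf r_\tau(0,Y)-c'_\tau|>\tau^{-1/7}\big)\to0 .
\]

Now let $Y$ be good and follow the path $s\mapsto(sm,Y)$, for which $\dot\Phi=m$ and $\dot X_>=0$. Since $\rho^{-1}$ and $\trho^{-1}$ are $\lesssim\langle l\rangle^{n+1}$, formula \eqref{eq:der} gives
\[
|\dot{\mathbf r}_\tau|\lesssim\|m\|_{H^{n+3}}\big(\|\chi_1F_1\|_\rho+\|\chi_1F_2\|_{\trho}\big).
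\]
By Lemma~\ref{lem:F}, $\sup_m|\mathbf r_\tau(m,Y)-c'_\tau|\to0$ in probability. Proposition~\ref{prop:q} gives the claim with $c_\tau=c'_\tau+\int e_\vartheta\,\E|\nabla X_<|^2$.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{th:prob}]
We realize $Y$ as the coordinate process on $C(\R^n)$. Part (1) is contained in Proposition~\ref{prop:q}. The dual lattice is countable, and $\cM$ is a countable union of balls. By Theorem~\ref{th:N}, Proposition~\ref{prop:t} and a diagonal argument, there are a deterministic sequence $\tau_j\to\infty$ and a Borel set $\cY$ of full measure with the following properties. Part (1) holds on $\cY$. For each $Y\in\cY$ and each $\vartheta$ in the dual lattice, $Y$ is good at $\tau_j$ for all large $j$, and
\[
\langle q^\diamond(m+\chi Y),e_\vartheta\rangle=\lim_{j\to\infty}\big(\mathbf t_{\tau_j}(m,Y)-c_{\tau_j}\big)\qquad\text{for all }m\in\cM .
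\]
By Proposition~\ref{prop:DN}, the right side is the same for two elements of $\cM\times\cY$ with the same Dirichlet-to-Neumann map. Their renormalized potentials therefore have the same Fourier coefficients.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nocut}]
Let $O$ be an open ball containing the closed $1$-neighbourhood of $\Omega$. Let $\chi^{(j)}$ be smooth, equal to $1$ on $\Omega$, and supported within distance $1/j$ of $\Omega$. Let $\cY'$ be the intersection of the sets given by Corollary~\ref{cor:main} for the pairs $(O,\chi^{(j)})$.

For $j$ large, the two conductivities $e^{2\chi^{(j)}Y_i}$ agree outside $\Omega$, and they have the same Dirichlet-to-Neumann map on $\Omega$. Take a solution in $O$ for the first one, and replace it inside $\Omega$ by the solution for the second one with the same trace. The result is a solution in $O$ for the second conductivity. So the Dirichlet-to-Neumann maps on $O$ agree, and Corollary~\ref{cor:main} gives $\chi^{(j)}Y_1=\chi^{(j)}Y_2$.
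\end{proof}

\appendix
\section{A Green operator}\label{app}
We prove Proposition~\ref{prop:green}. The convexified weight comes from~\cite{KSU}, and the use of two Carleman estimates to obtain a two-sided inverse follows~\cite{NS}. Let $O$ be a ball containing the $2$-neighbourhood of $\Omega$.

\begin{lemma}\label{lem:G0}
There is an operator $G_0$ on $L^2(O)$, of norm $O(\tau^{-1})$, such that $L_0G_0f=f$ in $O$ for all $f\in L^2(O)$, and $G_0L_0h=h$ for all $h\in H^2_0(O)$.
\end{lemma}
\begin{proof}
Let $\omega(x_1)=\mp\tau x_1+\lambda x_1^2/2$ with $\lambda>0$. The operator $e^\omega(-\Delta)e^{-\omega}$ has symmetric part $-\Delta-\omega'^2$ and antisymmetric part $2\omega'\partial_1+\lambda$. Their commutator is $4\lambda(\omega'^2-\partial_1^2)$. For large $\tau$ we have $|\omega'|\ge\tau/2$ on $O$, so
\[
\|e^\omega\Delta(e^{-\omega}f)\|_2\ge\lambda^{1/2}\tau\|f\|_2,\qquad f\in C_c^\infty(O).
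\]
Since $|\Sigma|\lesssim\tau$, a large $\lambda$ independent of $\tau$ absorbs $\Sigma$. Removing the bounded factor $e^{\lambda x_1^2/2}$ gives
\[
\tau\|h\|_2\lesssim\|L_0h\|_2\quad\text{and}\quad\tau\|h\|_2\lesssim\|L_0^*h\|_2,\qquad h\in H^2_0(O).
\]
The second estimate and the Riesz theorem give a linear right inverse of $L_0$ in $O$, of norm $O(\tau^{-1})$. The first estimate and ellipticity show that $L_0$ is injective on $H^2_0(O)$, with closed range. Define $G_0$ to be the inverse of $L_0$ on this range, and the right inverse on its orthogonal complement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
Let $\psi$ be a Schwartz function of integral one whose inverse Fourier transform is supported in the unit ball. Put $\cE=\psi*(1/p)$. The convolution kernel of $\cE(D)$ is then supported in the unit ball. As $\Gamma$ has codimension two,
\[
\int_{|h|\le1}|p(k-h)|^{-1}\dd h\lesssim\mu(k)^{-1}.
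\]
With the slow variation of $\mu$ this gives $|\cE|\lesssim\mu^{-1}$. The second bound of \eqref{eq:E} follows in the same way from
\[
1-p(k)\cE(k)=\int\psi(h)\,\frac{p(k-h)-p(k)}{p(k-h)}\dd h .
\]
These two bounds show that the product of $\cE(k+h)-\cE(k)$ with either $\tau$ or $p(k)$ is $O(\langle h\rangle^C|\kappa(k)|/\mu(k))$. This is the third bound.

Set $T_1=I-L_0\cE=(1-p\cE)-\Sigma\cE$ and $T_2=I-\cE L_0=(1-p\cE)-\cE\Sigma$. Both operators gain one derivative and enlarge supports by at most $1$. Moreover $L_0T_2=T_1L_0$. Let $G_0$ act on $L^2(\R^n)$ by restriction to $O$ and extension by zero, and define
\[
G=\cE+R,\qquad R=T_2\cE+T_2G_0T_1 .
\]
By \eqref{eq:E} we can write
\[
T_1=B_1\frac{|\kappa|}\mu,\qquad T_2=\frac{|\kappa|}\mu B_2,\qquad\cE=\tau^{-1}B_3\frac{|\kappa|}\mu,
\]
with $B_i$ bounded on $L^2$ uniformly in $\tau$. Since $|\kappa|/\mu=\tau\nu\mu^{-1/2}$, property (3) follows.

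Finally $L_0Gf=f+T_1(L_0G_0-I)T_1f$, and the last term vanishes in $\Omega$ by Lemma~\ref{lem:G0}. If $h\in H^1_0(\Omega)$, then $T_2h\in H^2_0(O)$, so
\[
GL_0h=h-T_2^2h+T_2G_0L_0T_2h=h .\qedhere
\]
\end{proof}

\end{document}
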